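\documentclass[11pt]{article}

\usepackage{amssymb, amsfonts, amsmath, enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\bn}{\mathbf n}
\newcommand{\Po}{\Pi_{\rm odd}}
\newcommand{\Pe}{\Pi_{\rm even}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}

\newenvironment{proof}{\trivlist \item[\hskip \labelsep\mbox{\it Proof:}]}{\hfill\mbox{$\square$}\endtrivlist}

\title{The cost of quantifier alternation\\ over the complex and the real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We present a deterministic algorithm that decides a first order sentence over $\C$ with $s$ atoms and alternating blocks of $n_1,\dots,n_\omega$ variables. The exponent of $s$ in its complexity is $\prod_{k\text{ odd}}(n_k+1)+\prod_{k\text{ even}}(n_k+1)-1$, whereas previous exponents involve the product of all the block sizes. Under the Exponential Time Hypothesis, we prove that this exponent is optimal up to an absolute constant, and that the full product is necessary both for $s$ over $\R$ and for the degree over either field.
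\end{abstract}

\section{Introduction}

Let $K$ be $\R$ or $\C$, and let $X_1,\dots,X_\omega$ be blocks of $n_1,\dots,n_\omega$ variables. Consider a sentence
\begin{equation}\label{eq:sentence}
Q_1X_1\ \dots\ Q_\omega X_\omega\ \ \varphi,
\end{equation}
where the quantifiers $Q_k\in\{\exists,\forall\}$ alternate and $\varphi$ is a Boolean combination of $s$ atoms, given by integer polynomials of degree at most $d$ with coefficients of at most $\tau$ bits. We study how the cost of deciding such a sentence over $K$ grows with $s$ and $d$ for a given \emph{type} $\bn=(n_1,\dots,n_\omega)$.

Algorithms that take advantage of the block structure have been known since the 1980s, both for algebraically closed fields (see, for instance, \cite{CG84}, \cite{Gri87}, \cite{Ier89}, \cite{FGM90}, \cite{PS98}) and for real closed fields (\cite{Gri88}, \cite{Ren92}, \cite{BPR96}). The procedure in \cite{BPR96} performs
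$$s^{(n_1+1)\cdots(n_\omega+1)}\,d^{\,O(n_1)\cdots O(n_\omega)}$$
arithmetic operations. In the bounds for all these algorithms, over either field, the exponents of $s$ and $d$ are at least of the order of $n_1\cdots n_\omega$. More recently, the Nullstellensatz problem (\cite{AGS26}) and real sentences with a fixed number of blocks (\cite{Mei26}) were placed in the counting hierarchy; those results concern complexity classes rather than these exponents.

The classical lower bounds (\cite{FR74}, \cite{Hei83}, \cite{Wei88}, \cite{DH88}, \cite{BD07}) let the number of alternations grow, and most of them estimate the size of an equivalent quantifier-free formula or of a cell decomposition. They leave open whether the product of the block sizes is needed in order to \emph{decide} sentences of a given type.

Here we answer this question, and the answer depends on the field. Set
$$\Po=\prod_{k\text{ odd}}(n_k+1),\qquad \Pe=\prod_{k\text{ even}}(n_k+1),\qquad \Pi=\Po\,\Pe .$$
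Our first theorem states that, over $\C$, the product $\Po\Pe$ in the exponent of $s$ can be replaced by a sum.

\begin{theorem}\label{thm:algorithm}
For every fixed type $\bn$, there is a deterministic algorithm that decides the sentences (\ref{eq:sentence}) over $\C$ within
$$s^{\,\Po+\Pe-1}\,(d\,\tau\log s)^{O(1)}$$
bit operations. If the formula has a fixed number $n_0$ of free variables, an equivalent quantifier-free formula can be computed within this bound multiplied by $s^{\,n_0\max\{\Po,\Pe\}}$.
\end{theorem}

For $\omega$ blocks of $m$ variables, the order of the exponent drops from $m^{\omega}$ to $m^{\lceil\omega/2\rceil}$. For $2r$ alternating quantifiers on single variables, the exponent is $2^{r+1}-1$, while $\Pi=4^r$.

Let $\sigma_K(\bn)$ be the infimum of the numbers $e$ such that sentences of type $\bn$ over $K$ can be decided within $s^e(d\tau)^{O(1)}$ bit operations. Define $\alpha_K(\bn)$ in the same way from the bound $(d\tau)^es^{O(1)}$. Our second theorem estimates these four exponents under the Exponential Time Hypothesis (ETH) of \cite{IP01}.

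\begin{theorem}\label{thm:exponents}
Assume ETH. There are constants $c,C>0$ such that, for every $\omega\ge1$ and every type $\bn=(n_1,\dots,n_\omega)$:
\begin{enumerate}[(a)]
\item $c\,(\Po+\Pe)\le\sigma_\C(\bn)\le\Po+\Pe-1$;
\item $c\,\Po\Pe\le\sigma_\R(\bn)\le\Po\Pe+1$;
\item $c\,n_1\cdots n_\omega\le\alpha_K(\bn)\le C^{\omega}n_1\cdots n_\omega$, for $K=\R$ and for $K=\C$.
\end{enumerate}
The lower bounds in (a) and (b) hold already for sentences with linear atoms.
\end{theorem}

The upper bounds in (b) and (c) are those of \cite{BPR96}. To our knowledge, the other inequalities are new. Under the Strong Exponential Time Hypothesis (SETH), we also obtain the leading constant in (a) when $\omega$ is odd and the blocks have a common size $m\to\infty$: then $\sigma_\C(\bn)=(1+o(1))\,m^{(\omega+1)/2}$. Finally, the product of the block sizes already appears in a natural geometric problem of bounded degree.

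\begin{theorem}\label{thm:surjective}
Assume ETH. There is $\varepsilon>0$ such that no algorithm decides within $O(2^{\varepsilon m^2})$ bit operations whether a polynomial map $K^m\to K^{m'}$, with $m'\le m$, degree at most $3$ and integer coefficients of bounded size, is surjective.
\end{theorem}

This matches the bound $2^{O(m^2)}$ given by \cite{BPR96}.

Theorem \ref{thm:algorithm} is unconditional. It rests on the fact that a constructible condition is constant on an irreducible variety outside a list of proper subvarieties, and that the length of this list is raised to a power only at every other block. This effect is analogous to the square root saving of alpha-beta pruning (\cite{KM75}), and the search resembles the counterexample-guided procedures used in automated reasoning (see \cite{BJ15}). Our lower bounds adapt the device of \cite{FR74}, \cite{Hei83}, \cite{Wei88} and \cite{DH88} that defines high iterates of a map by reusing variables; a tent map is iterated in this way in \cite{BD07}.

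Two points remain open. We do not optimize the exponent of $d$ in Theorem \ref{thm:algorithm}, so the upper bounds for $\sigma_\C$ and $\alpha_\C$ come from different algorithms. Also, the two sides of (c) differ by a factor that depends on $\omega$.

Section \ref{sec:prelim} fixes the notation and states the known results we use. Section \ref{sec:theoretical} contains the lower bounds in Theorem \ref{thm:exponents} and the proof of Theorem \ref{thm:surjective}. In Section \ref{sec:algorithms} we describe the algorithm, run it on an example and prove Theorem \ref{thm:algorithm}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notation}

A \emph{variety} is a subset of some $\C^m$ defined by polynomials with rational coefficients. Irreducibility and irreducible components are always understood over $\Q$, and irreducible varieties are nonempty. If $\pi$ is a coordinate projection, we say that $Y$ \emph{dominates} $W$ when $\overline{\pi(Y)}=W$. For a finite list $\cE$ of varieties, $\bigcup\cE$ denotes the union of its members.

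We write $X_k=(X_{k,1},\dots,X_{k,n_k})$, and $X_0$ for the block of $n_0\ge0$ free variables. The atoms are $f=0$ and $f\ne0$, and over $\R$ also $f>0$ and $f\ge0$. Negations are absorbed into the atoms, and $s$ counts atoms with repetitions. We assume $s,d,\tau\ge2$. For $k\ge1$, let
$$\pi_k=\prod_{k\le i\le\omega}(n_i+1),\qquad \nu_k=\prod_{k\le i\le\omega}n_i,\qquad \beta_k=\prod_{\substack{k\le i\le\omega\\ i\equiv k\ (2)}}(n_i+1).$$
These numbers equal $1$ for $k>\omega$. Note that $\beta_1=\Po$, $\beta_2=\Pe$, and $\beta_k=(n_k+1)\beta_{k+2}$ for $k\le\omega$.

An \emph{$E_k$-formula} is a formula $\exists X_k\forall X_{k+1}\cdots\psi$, where the alternating prefix ends with the block $X_\omega$ and $\psi$ is quantifier-free. For $k>\omega$, this just means a quantifier-free formula.

\subsection{Algorithms and codification}

Our algorithms are deterministic, and we count bit operations on a random access machine. Input polynomials are given by their nonzero terms. Logarithms are to base $2$. Except in Section \ref{sec:surj}, the block sizes are fixed and the constants in the $O$ notation may depend on them.

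The exponents $\sigma_K$ and $\alpha_K$ are at least $1$, because in the worst case a constant fraction of the atoms, or of the bits of a coefficient, has to be read. They do not depend on $Q_1$, since a sentence can be negated. They do not increase when the first block is deleted from the type, since a block can be left unused.

A variety is encoded by equations with integer coefficients, and its \emph{size} is the number of bits of their dense representation. We rely on three earlier algorithms:
\begin{itemize}
\item For a fixed number of variables, equations for each irreducible component of a variety can be computed in time polynomial in its size (\cite{Chi86}, \cite{Gri86}).
\item For a fixed number of variables, any first order formula over $\C$ with densely encoded integer polynomials can be transformed in polynomial time into an equivalent disjunction of formulas $g_1=\dots=g_r=0\wedge h\ne0$ (\cite{CG84}, \cite{Gri87}).
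\item For an absolute constant $C_0$, a sentence (\ref{eq:sentence}) over $\R$ can be decided with at most $s^{\Pi}d^{\,C_0^\omega\nu_1}$ evaluations of the Boolean combination and arithmetic operations, on integers of at most $\tau d^{\,C_0^\omega\nu_1}$ bits (\cite{BPR96}, \cite[Chapter 14]{BPR06}).
\end{itemize}
The last one gives the upper bounds in Theorem \ref{thm:exponents}(b) and (c), after separating real and imaginary parts when $K=\C$.

The Zariski closure of $\{g_1=\dots=g_r=0,\ h\ne0\}$ is the union of the components of $V(g_1,\dots,g_r)$ on which $h$ does not vanish identically. So, in a fixed ambient dimension, the first two algorithms perform the following \emph{basic operations} in polynomial time: testing an inclusion of varieties, and computing the components of $Y\cap Y'$, of $\overline{\pi(Y)}$ and of $\overline{W\setminus\pi(Y)}$.

ETH asserts that there is $0<\delta\le1$ such that the satisfiability of $3$-CNF formulas in $N$ variables cannot be decided in time $O(2^{\delta N})$. By \cite{IPZ01}, it implies the same assertion, with another constant, for the number of clauses in place of $N$. SETH asserts that for every $\delta<1$ there is $q$ such that the satisfiability of $q$-CNF formulas cannot be decided in time $O(2^{\delta N})$ (see \cite{IP01}). For fixed $q$, we may assume that a $q$-CNF formula has $N^{O(1)}$ clauses.

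\section{Theoretical results}\label{sec:theoretical}

\subsection{Sharing a quantifier prefix}

In our reductions, the first block encodes a Boolean assignment and the other blocks read it. The next lemma allows many readings to use the same variables.

\begin{lemma}\label{lem:merge}
Let $1\le k\le\omega$.
\begin{enumerate}[(a)]
\item Let $G_1,\dots,G_m$ be pairwise incompatible quantifier-free formulas in $X_0,\dots,X_k$, and let $\Psi_1,\dots,\Psi_m$ be $E_{k+1}$-formulas. Then $\bigvee_\mu\exists X_k\,(G_\mu\wedge\neg\Psi_\mu)$ is equivalent to an $E_k$-formula with the same atoms, up to negation.
\item A conjunction of $m$ $E_{k+2}$-formulas not involving $X_{k+1}$ is equivalent to the negation of an $E_{k+1}$-formula with the same atoms and at most $m$ additional atoms $X_{k+1,1}=\mu$, up to negation.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\neg\Psi_\mu=\mathbf Q\,\psi_\mu$, where $\mathbf Q$ is the common prefix $\forall X_{k+1}\exists X_{k+2}\cdots$. For given values of $X_0,\dots,X_k$, at most one $G_\mu$ holds. Hence $\bigvee_\mu(G_\mu\wedge\mathbf Q\,\psi_\mu)$ is equivalent to $\mathbf Q\bigvee_\mu(G_\mu\wedge\psi_\mu)$, which proves (a).

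Part (b) is trivial if $k=\omega$. Otherwise, the negation of $\bigwedge_\mu\Psi_\mu$ is equivalent to $\bigvee_\mu\exists X_{k+1}(X_{k+1,1}=\mu\wedge\neg\Psi_\mu)$, and (a) applies.
\end{proof}

\subsection{The number of atoms over the complex numbers}

Let $U$ be an affine form with integer coefficients. A \emph{digit condition of length $\ell$} on $U$ says that $U$ is an integer with $0\le U<2^\ell$, and it may also prescribe one of its binary digits. By expansion in base $2^\ell$, a digit condition of length $(h+1)\ell$ on $U$ holds if and only if there exist $z_1,\dots,z_h\in\C$ such that the $h+1$ forms
\begin{equation}\label{eq:digits}
U-\sum_{1\le r\le h}2^{r\ell}z_r,\quad z_1,\ \dots,\ z_h
\end{equation}
satisfy certain digit conditions of length $\ell$.

\begin{lemma}\label{lem:digits}
Let $k,b\ge1$, and let $U$ be an affine form in the blocks preceding $X_k$, with coefficients of $O(b)$ bits. A digit condition of length $b\beta_k$ on $U$ is equivalent over $\C$ to an $E_k$-formula, whose free variables are those of $U$, having $O(2^b)$ linear atoms with coefficients of $O(b)$ bits.
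\end{lemma}

\begin{proof}
If $k>\omega$, the condition is a disjunction of at most $2^b$ equations $U=a$. If $k\le\omega$, use (\ref{eq:digits}) with $h=n_k$, $\ell=b\beta_{k+2}$ and $z_r=X_{k,r}$. By descending induction, the resulting $n_k+1$ conditions are $E_{k+2}$-formulas. By Lemma \ref{lem:merge}(b), their conjunction preceded by $\exists X_k$ is an $E_k$-formula.
\end{proof}

Let $\gamma_1=n_1n_3\beta_5$ and $\gamma_2=n_2n_4\beta_6$, where a factor $n_k$ with $k>\omega$ is omitted.

\begin{proposition}\label{prop:sigmaC}
ETH implies $\sigma_\C(\bn)\ge\delta\max\{\gamma_1,\gamma_2\}\ge\delta(\Po+\Pe)/8$. SETH implies $\sigma_\C(\bn)\ge\max\{\gamma_1,\gamma_2\}$.
\end{proposition}

\begin{proof}
Take a $q$-CNF formula in $N$ variables. Let $b=\lceil N/\gamma_1\rceil$ and $J=b\gamma_1/n_1$, and label the Boolean variables by distinct pairs $(i,j)$ with $1\le i\le n_1$ and $0\le j<J$. Replace each literal in the variable $(i,j)$ by the digit condition of length $J$ on $X_{1,i}$ that prescribes the corresponding value of the $j$th digit. Two opposite literals cannot hold at the same time, and every assignment is encoded by some $X_1$. So the resulting condition holds for some $X_1\in\C^{n_1}$ if and only if the formula is satisfiable.

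If $\omega\le2$, then $J=b$ and this condition is quantifier-free. Assume $\omega\ge3$, so that $J=n_3b\beta_5$. Split the $\mu$th literal of a clause as in (\ref{eq:digits}) into $n_3$ conditions of length $b\beta_5$, using the variables $X_{3,2},\dots,X_{3,n_3}$. By Lemmas \ref{lem:digits} and \ref{lem:merge}(b), this literal is equivalent to $\exists X_3(X_{3,1}=\mu\wedge\neg\Psi_\mu)$ for an $E_4$-formula $\Psi_\mu$. By Lemma \ref{lem:merge}(a), each clause is an $E_3$-formula. By Lemma \ref{lem:merge}(b), the conjunction of the clauses is the negation of an $E_2$-formula.

In both cases we obtain, in time $2^bN^{O(1)}$, a sentence of type $\bn$ with $s=2^bN^{O(1)}$ linear atoms and $\tau=O(N)$. Thus, for every $e>\sigma_\C(\bn)$, satisfiability can be decided in time $2^{eN/\gamma_1}N^{O(1)}$. This proves the bounds involving $\gamma_1$. Those involving $\gamma_2$ follow by deleting the first block, and they are trivial for $\omega=1$. Finally, $\gamma_1\ge\Po/4$ and $\gamma_2\ge\Pe/4$.
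\end{proof}

If $\omega$ is odd and every block has size $m$, both $\gamma_1$ and $\Po+\Pe-1$ are $(1+o(1))\,m^{(\omega+1)/2}$. Together with Theorem \ref{thm:algorithm}, this gives the asymptotic value stated in the introduction.

\begin{remark}
For elimination with one free variable, the exponent of $s$ in Theorem \ref{thm:algorithm} is optimal within a factor $3$ without any hypothesis. By Lemma \ref{lem:digits}, the set $\{0,\dots,2^{b\beta_k}-1\}$ or its complement is defined with $O(2^b)$ linear atoms, for $k=1,2$. Each of these integers must be a root of a nonzero polynomial occurring in an equivalent quantifier-free formula. By Descartes' rule of signs, that formula has at least $2^{b\beta_k}-1$ monomials.
\end{remark}

\subsection{The real numbers}

Let $T$ be either of the maps $x\mapsto1-2|x|$ and $x\mapsto1-2x^2$, and let $T^j$ be its $j$th iterate. Both maps send $[-1,1]$ into itself, and they send each of $(-1,0)$ and $(0,1)$ onto $(-1,1)$. By taking successive preimages, we see that every sequence of $J$ strict signs is attained by $(x,T(x),\dots,T^{J-1}(x))$ for some $x\in(-1,1)$.

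An \emph{iteration condition of length $j$} is a condition $T^j(U)\bowtie V$, where ${\bowtie}\in\{=,\ne,>,\le\}$, the term $U$ is a variable minus an integer, and $V$ is such a term or $0$. Its negation is a condition of the same kind. Suppose $j\le(h+1)\ell$ and write $j=j_0+\dots+j_h$ with $0\le j_r\le\ell$. If $z_0:=U$ lies in $[-1,1]$, the condition is equivalent to
\begin{equation}\label{eq:iterates}
\exists z_1,\dots,z_h\in[-1,1]:\quad\bigwedge_{0\le r<h}T^{j_r}(z_r)=z_{r+1}\ \ \wedge\ \ T^{j_h}(z_h)\bowtie V.
\end{equation}
Let $G_{k,\mu}$ be the formula saying that $X_{k,r}-3\mu\in[-1,1]$ for all $r$. For fixed $k$, these formulas are pairwise incompatible.

\begin{lemma}\label{lem:iterates}
Let $2\le k\le\omega+1$ and $b\ge1$. Consider $m$ iteration conditions of length at most $b\pi_k$ in the blocks preceding $X_k$. There is an $E_k$-formula that is equivalent to their disjunction whenever their terms $U$ lie in $[-1,1]$, and whose quantifier-free part is built from $O(m)$ linear inequalities and iteration conditions of length at most $b$.
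\end{lemma}

\begin{proof}
There is nothing to prove for $k=\omega+1$. For $k\le\omega$, apply (\ref{eq:iterates}) to the $\mu$th condition with $h=n_k$, $\ell=b\pi_{k+1}$ and $z_r=X_{k,r}-3\mu$. The negation of the conjunction in (\ref{eq:iterates}) is a disjunction of $n_k+1$ conditions of length at most $b\pi_{k+1}$. By descending induction, it is equivalent to an $E_{k+1}$-formula $\Psi_\mu$ whenever $U\in[-1,1]$ and $G_{k,\mu}$ holds. So the $\mu$th condition is equivalent to $\exists X_k(G_{k,\mu}\wedge\neg\Psi_\mu)$, and Lemma \ref{lem:merge}(a) finishes the proof.
\end{proof}

Here every block multiplies the length, because iteration conditions are closed under negation. Digit conditions are not, and so only every other block contributes in Lemma \ref{lem:digits}.

\begin{proposition}\label{prop:real}
ETH implies $\sigma_\R(\bn)\ge\delta\,\Pi/6$ and $\alpha_\R(\bn)\ge\delta\,\Pi/36$.
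\end{proposition}

\begin{proof}
Take a $3$-CNF formula in $N$ variables and let $b=\lceil6N/\Pi\rceil$. If $\omega=1$, let $J=b$. If $\omega\ge2$, let $h=\lfloor n_2/3\rfloor$ and $J=(h+1)b\pi_3$. Since $n_1\ge(n_1+1)/2$ and $h+1\ge(n_2+1)/3$, we have $n_1J\ge N$.

Label the Boolean variables by distinct pairs $(i,j)$ with $1\le i\le n_1$ and $0\le j<J$. A point $X_1\in[-1,1]^{n_1}$ encodes the assignment in which $(i,j)$ is true if and only if $T^j(X_{1,i})>0$, and every assignment is obtained in this way. The failure of a clause is a conjunction of three iteration conditions of length at most $J$.

We claim that, on $[-1,1]^{n_1}$, the failure of some clause is expressed by an $E_2$-formula $\Psi$ built from $N^{O(1)}$ linear inequalities and iteration conditions of length at most $b$. This is clear if $\omega=1$. Otherwise, apply (\ref{eq:iterates}) with $\ell=b\pi_3$ to the three conditions of the $\mu$th clause, using three disjoint groups of $h$ terms $X_{2,r}-3\mu$. By Lemma \ref{lem:iterates}, the failure of this clause is equivalent to $\exists X_2(G_{2,\mu}\wedge\neg\Psi_\mu)$ for an $E_3$-formula $\Psi_\mu$. The claim follows from Lemma \ref{lem:merge}(a).

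The sentence $\exists X_1(X_1\in[-1,1]^{n_1}\wedge\neg\Psi)$ has a prenex form of type $\bn$, and it is true if and only if the given formula is satisfiable. All the integer shifts in it are $N^{O(1)}$.

For $T(x)=1-2|x|$, the iterate $T^j$ is piecewise affine with $2^j$ pieces, whose endpoints and coefficients have $O(j)$ bits. So the sentence can be written in time $2^bN^{O(1)}$, with $s=2^bN^{O(1)}$ linear atoms and $\tau=O(N)$. It follows that $6\sigma_\R(\bn)/\Pi\ge\delta$.

For $T(x)=1-2x^2$, each iteration condition is a single atom. Then $s=N^{O(1)}$, $d\le2^b$ and $\tau\le2^bN^{O(1)}$, and the sentence can be written in time $2^{4b}N^{O(1)}$. For $e>\alpha_\R(\bn)\ge1$, satisfiability is then decided in time $2^{6eb}N^{O(1)}$. It follows that $36\alpha_\R(\bn)/\Pi\ge\delta$.
\end{proof}

\subsection{The degree over the complex numbers}

Signs are not available over $\C$, so we encode assignments by roots of unity. A \emph{monomial condition of length $\ell$} is a condition $U_1^{e_1}\cdots U_t^{e_t}\bowtie V$, where ${\bowtie}\in\{=,\ne\}$, the $U_i$ are variables, $V$ is a variable or $1$, and $0\le e_i\le2^\ell$. Its negation is a condition of the same kind.

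Given a condition of length $(h+1)\ell$, let $R=2^\ell$ and write $e_i=\sum_{r=0}^he_{ir}R^r$ with $0\le e_{ir}\le R$. Put $M_r=\prod_iU_i^{e_{ir}}$ and $z_{h+1}=1$. By Horner's rule, the condition is equivalent to
\begin{equation}\label{eq:horner}
\exists z_1,\dots,z_h:\quad\bigwedge_{1\le r\le h}z_{r+1}^RM_r=z_r\ \ \wedge\ \ z_1^RM_0\bowtie V.
\end{equation}
This involves $h+1$ conditions of length $\ell$, each with at most $t+1$ factors.

\begin{lemma}\label{lem:monomials}
Let $2\le k\le\omega+1$ and $b\ge1$. A disjunction of $m$ monomial conditions of length $b\nu_k$ with $O(1)$ factors, in the blocks preceding $X_k$, is equivalent to an $E_k$-formula with $O(m)$ atoms. Each atom has at most two terms and degree $O(2^b)$.
\end{lemma}

\begin{proof}
The case $k=\omega+1$ is clear. For $k\le\omega$, apply (\ref{eq:horner}) to the $\mu$th condition with $h=n_k-1$, $\ell=b\nu_{k+1}$ and $z_r=X_{k,r+1}$. By descending induction, this condition is equivalent to $\exists X_k(X_{k,1}=\mu\wedge\neg\Psi_\mu)$ for an $E_{k+1}$-formula $\Psi_\mu$. Now use Lemma \ref{lem:merge}(a).
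\end{proof}

\begin{proposition}\label{prop:alphaC}
ETH implies $\alpha_\C(\bn)\ge\delta\,n_1\cdots n_\omega/12$.
\end{proposition}

\begin{proof}
The bound is trivial if every block has size $1$. Otherwise, after deleting the leading blocks of size $1$, we may assume $n_1\ge2$. Write $X_1=(g,x_1,\dots,x_{n_1-1})$.

Take a $3$-CNF formula in $N$ variables. Let $\mathcal P$ be the shortest initial segment of the primes such that $(n_1-1)\sum_{p\in\mathcal P}\lfloor\log p\rfloor\ge N$, and let $D$ be the product of its elements. There are at most $N$ of these primes, so each is $N^{O(1)}$. Since $\log p\le2\lfloor\log p\rfloor$, we have $\log D\le4N/n_1+O(\log N)$.

Call $X_1$ \emph{admissible} if $g$ has order $D$ in $\C^*$ and $x_i^D=1$ for all $i$. It fails to be admissible exactly when one of the following monomial conditions holds:
$$g^D\ne1,\qquad g^{D/p}=1\ \ (p\in\mathcal P),\qquad x_i^D\ne1\ \ (1\le i<n_1).$$
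If $X_1$ is admissible, then $x_i=g^{-A_i}$ for a unique residue $A_i$ modulo $D$. For $0\le a<p$,
\begin{equation}\label{eq:residue}
A_i\equiv a\pmod p\quad\Longleftrightarrow\quad x_i^{D/p}g^{aD/p}=1.
\end{equation}
We identify the Boolean variables with distinct digits among the $\lfloor\log p\rfloor$ lowest binary digits of the remainders of $A_i$ modulo $p$, for all $i$ and $p$. By the Chinese remainder theorem, every assignment arises from an admissible point. The failure of a clause depends on three remainders, so it is a disjunction of $N^{O(1)}$ conjunctions of three conditions (\ref{eq:residue}).

Consequently, the property that $X_1$ is not admissible or falsifies some clause is a disjunction of $N^{O(1)}$ conjunctions. Each of them consists of at most three monomial conditions with exponents at most $D$. Let
$$b=\lceil3\log D/\nu_2\rceil\le12N/\nu_1+O(\log N).$$
If $\omega=1$, these conditions have length $b$. If $\omega\ge2$, let $h=\lfloor(n_2-1)/3\rfloor$, so that $(h+1)b\nu_3\ge\log D$. Apply (\ref{eq:horner}) with $\ell=b\nu_3$ to the conditions in the $\mu$th conjunction, using disjoint groups of $h$ variables among $X_{2,2},\dots,X_{2,n_2}$, and add the condition $X_{2,1}=\mu$. By Lemmas \ref{lem:monomials} and \ref{lem:merge}(a), the property is expressed by an $E_2$-formula.

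In both cases we get an $E_2$-formula $\Psi$ such that $\exists X_1\neg\Psi$ is true if and only if the given formula is satisfiable. This sentence is written in time $N^{O(1)}$ and has $s,\tau=N^{O(1)}$ and $d=O(2^b)$. Hence $12\alpha_\C(\bn)/\nu_1\ge\delta$.
\end{proof}

Propositions \ref{prop:sigmaC}, \ref{prop:real} and \ref{prop:alphaC} give all the lower bounds in Theorem \ref{thm:exponents}, with $c=\delta/36$.

\subsection{Surjectivity of cubic maps}\label{sec:surj}

We now prove Theorem \ref{thm:surjective}. It suffices to treat $K=\C$, since a complex map can be regarded as a real one in twice as many variables.

A \emph{quadratic program} with inputs $x=(x_1,\dots,x_l)$ and $e=(e_1,\dots,e_r)$ is a sequence of steps $y_j=q_j(x,e,y_1,\dots,y_{j-1})$, for $1\le j\le L$, where the $q_j$ are integer polynomials of degree at most $2$. We single out three of the variables $y_j$ as outputs and call them $P_1,P_2,P_3$. Let $S\subset\C^l$ be the set of those $x$ for which the three outputs vanish for every $e\in\{0,1\}^r$.

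\begin{lemma}\label{lem:map}
Let $R_1,\dots,R_u$, with $u=r+L$, be the polynomials $e_i^2-e_i$ and $y_j-q_j$. Consider the map of degree at most $3$
$$F(x,e,y,w)=\Big(x,\ R_1,\dots,R_u,\ \sum_{1\le i\le u}w_iR_i+\sum_{1\le t\le3}w_{u+t}P_t\Big).$$
The complement of its image is $S\times\{0\}\times\C^*$.
\end{lemma}

\begin{proof}
Fix a target $(x,z,z')\in\C^l\times\C^u\times\C$. The system $(R_1,\dots,R_u)=z$ can always be solved, first for $e$ and then for $y_1,\dots,y_L$ in turn. If $z'=0$, take $w=0$. If $z\ne0$, the last coordinate of $F$ is a nonzero linear form in $w$, so it takes the value $z'$. If $z=0$, the solutions of the system are the runs of the program with $e\in\{0,1\}^r$. In this case a value $z'\ne0$ is attained exactly when some output is nonzero in one of these runs.
\end{proof}

Take a $3$-CNF formula with $M$ clauses. Let $n$ be the least power of $2$ with $n^2\ge3M$, and let $I=\{0,\dots,n-1\}$. Label the Boolean variables by distinct elements of $I^2$, and list the clauses, with repetitions, as a family indexed by $I^2$. (Clauses are addressed by tuples in a similar way in \cite{GL26}, for quantified Boolean formulas.) For $t=1,2,3$, let the $t$th literal of the clause $(a,b)$ assert that the variable $(i_t,j_t)$ has the value $\epsilon_t\in\{0,1\}$. Thus $i_t$, $j_t$ and $\epsilon_t$ are functions of $(a,b)$.

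We build a program with inputs $x=(g,x_0,\dots,x_{n-1})$ and $e$. The vector $e$ consists of the binary digits of two indices $a,b\in I$ and of three integers $C_t=\sum_{j\in I}e_{t,j}2^j$. For Boolean $e$, each of the following is computed in $O(n)$ steps with bounded coefficients:
\begin{itemize}
\item The indicators $[a=i]$ and $[b=i]$ for $i\in I$, by a binary tree of products.
\item The values $[i_t=i]$, $[j_t=i]$ for $i\in I$, and $\epsilon_t$. Each takes one step, because any $\{0,1\}$-valued function of $(a,b)$ is a bilinear form in the previous indicators.
\item The values $x_a$, $x_{i_t}$ and $e_{t,j_t}$, in one step each.
\item The powers $g^{2^j}$ for $j\in I$, and $\xi_t=x_{i_t}\prod_{j\in I}\big(1+e_{t,j}(g^{2^j}-1)\big)=x_{i_t}g^{C_t}$.
\item The outputs
$$P_1=g^{2^{n-1}}+1,\qquad P_2=x_a^{2^n}-1,\qquad P_3=\prod_{1\le t\le3}\Big((e_{t,j_t}-\epsilon_t)\prod_{j\in I}(1+\xi_t^{2^j})\Big).$$
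\end{itemize}

The outputs $P_1$ and $P_2$ vanish for every Boolean $e$ if and only if $g$ has order $2^n$ and $x_i=g^{-A_i}$ for integers $0\le A_i<2^n$. Such a point $x$ encodes the assignment that gives the variable $(i,j)$ the $j$th digit of $A_i$, and every assignment is encoded. At such a point $\xi_t^{2^n}=1$. So the product
$$\prod_{j\in I}(1+\xi_t^{2^j})=\sum_{0\le j<2^n}\xi_t^{\,j}$$
is nonzero if and only if $\xi_t=1$, that is, $C_t=A_{i_t}$. Hence $P_3\ne0$ for some Boolean $e$ if and only if the assignment falsifies some clause.

It follows that $S$ is empty exactly when the formula is unsatisfiable. By Lemma \ref{lem:map}, this happens exactly when $F$ is surjective. The map $F$ is constructed in polynomial time and has $m=O(n)=O(\sqrt M)$ variables, which proves Theorem \ref{thm:surjective}.

\begin{remark}
The set $S$ above is finite, so the image of $F$ is always dense. Therefore, the same lower bound holds for deciding whether the image of a cubic map is closed, even when its closure is known.
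\end{remark}

\section{Algorithms}\label{sec:algorithms}

In this section $K=\C$. Given a formula and an irreducible variety $W$ in the space of its free variables, we will compute a \emph{generic evaluation} of the formula on $W$. By this we mean a pair $(v,\cE)$, where $v$ is a truth value and $\cE$ is a list of irreducible proper subvarieties of $W$, such that the formula has the value $v$ at every point of $W\setminus\bigcup\cE$.

\subsection{A subroutine}

Let $W\subset\C^m$ be irreducible, let $\pi:\C^m\times\C^n\to\C^m$ be the projection, and let $Y\subset W\times\C^n$ be an irreducible variety dominating $W$. Given a list $\cE$ of proper subvarieties of $Y$, we need to cover $W\setminus\pi(Y\setminus\bigcup\cE)$ by proper subvarieties of $W$, whose number must be linear in $\#\cE$.

To this end, we specialize coordinates at integers until the generic fiber of $\pi$ is finite. This standard reduction is used, for instance, in \cite[Proposition 5]{HJS14}. Here the integers are chosen deterministically, and so that the slice lies in no member of $\cE$. We write $z_1,\dots,z_n$ for the coordinates of $\C^n$, and $\rho_i(w,z)=(w,z_i)$.

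\bigskip
\noindent\hrulefill

\noindent\textbf{Algorithm} \texttt{Witness}

\medskip
\noindent INPUT: Irreducible varieties $W$ and $Y\subset W\times\C^n$ such that $Y$ dominates $W$, and a list $\cE$ of irreducible proper subvarieties of $Y$.
\begin{enumerate}
\item For $i=1,\dots,n$, if $\overline{\rho_i(Y)}=W\times\C$:
\begin{enumerate}
\item Compute the components of $Z:=\overline{(W\times\C)\setminus\rho_i(Y)}$.
\item Find the least integer $a\ge0$ such that $z_i-a$ vanishes identically on no component of $Z$ and on no member of $\cE$.
\item Choose a component $Y'$ of $Y\cap\{z_i=a\}$ that dominates $W$.
\item Replace $\cE$ by the list of the components of $E\cap Y'$, for $E\in\cE$, and replace $Y$ by $Y'$.
\end{enumerate}
\item Let $\cF$ consist of the components of $\overline{W\setminus\pi(Y)}$ and the varieties $\overline{\pi(E)}$, for $E\in\cE$.
\end{enumerate}
\noindent OUTPUT: The list $\cF$.

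\noindent\hrulefill
\bigskip

\begin{lemma}\label{lem:witness}
Algorithm \emph{\texttt{Witness}} returns a list $\cF$ of irreducible proper subvarieties of $W$ such that, for the input $Y$ and $\cE$,
$$W\setminus\textstyle\bigcup\cF\ \subset\ \pi(Y\setminus\bigcup\cE).$$
Let $m$ and $n$ be fixed, and let $B\ge2$ bound $\log(\#\cE+1)$ and the size of each input variety. Then the members of $\cF$ have size $B^{O(1)}$, and both $\#\cF$ and the complexity are at most $(\#\cE+1)B^{O(1)}$.
\end{lemma}

\begin{proof}
Consider an execution of steps (a)--(d). The set $\rho_i(Y)$ is constructible and dense in the irreducible variety $W\times\C$, so $Z$ is a proper subvariety. The irreducible variety $W\times\{a\}$ has codimension $1$ in $W\times\C$. If it were contained in $Z$, it would be a component of $Z$, contrary to the choice of $a$. Hence $\pi(Y\cap\{z_i=a\})$ contains the dense set $\{w\in W\mid(w,a)\notin Z\}$, and so $Y'$ exists.

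The coordinate $z_i$ is not constant on $Y$, so $\dim Y'=\dim Y-1$ by Krull's principal ideal theorem. A member of $\cE$ containing $Y'$ would therefore be equal to $Y'$, again contrary to the choice of $a$. Thus, after step (d), the pair $(Y,\cE)$ still satisfies the input conditions, and the set $Y\setminus\bigcup\cE$ has been replaced by a subset.

After the $i$th iteration, $z_i$ is algebraic over $\Q(W)$ on $Y$, and this remains true on every irreducible subvariety of $Y$ that dominates $W$. So $\dim Y=\dim W$ in Step 2. Then each $E\in\cE$ has dimension less than $\dim W$, and all the members of $\cF$ are proper subvarieties of $W$. A point of $W\setminus\bigcup\cF$ has a preimage in $Y$, and this preimage lies in no $E\in\cE$. This proves the inclusion.

A nonempty variety lies in at most one hyperplane $z_i=a$, and the value $a$ can be read from the closure of its projection to the $z_i$-axis. Sorting these values gives the integer in step (b). It is at most $\#\cE$ plus the number of components of $Z$, so it has $B^{O(1)}$ bits. Each of the $n$ iterations, as well as Step 2, performs $B^{O(1)}$ basic operations for $Y$ and for each member of $\cE$. The estimates follow.
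\end{proof}

\subsection{An algorithm for generic evaluation}

For $1\le k\le\omega+1$, let $\Phi_k$ be the formula $Q_kX_k\dots Q_\omega X_\omega\,\varphi$, so that $\Phi_{\omega+1}=\varphi$. For $k\le\omega$, let $v_k$ be the value of $\Phi_k$ that a single choice of $X_k$ can establish: $v_k$ is \emph{true} if $Q_k=\exists$ and \emph{false} if $Q_k=\forall$. Since the quantifiers alternate, $v_{k+1}=\neg v_k$ for $k<\omega$. We write $\pi$ for the projection that forgets $X_k$.

\bigskip
\noindent\hrulefill

\noindent\textbf{Algorithm} $\texttt{GenEval}_k$

\medskip
\noindent INPUT: An irreducible variety $W\subset\C^{n_0+\dots+n_{k-1}}$.
\begin{enumerate}
\item If $k=\omega+1$:
\begin{enumerate}
\item Determine which polynomials of $\varphi$ vanish identically on $W$. Let $v$ be the value of $\varphi$ when these polynomials are zero and the others are not.
\item Let $\cE$ be the list of the components of $W\cap V(f)$, for the other polynomials $f$. Return $(v,\cE)$.
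\end{enumerate}
\item Set $\cL:=(W\times\C^{n_k})$ and $\cF:=\emptyset$.
\item While $\cL$ is not empty:
\begin{enumerate}
\item Remove a variety $Y$ from $\cL$ and compute $(v,\cE):=\texttt{GenEval}_{k+1}(Y)$.
\item If $v=v_k$, return $(v_k,\texttt{Witness}(W,Y,\cE))$.
\item For each $E\in\cE$: if $E$ dominates $W$, add $E$ to $\cL$; otherwise, add $\overline{\pi(E)}$ to $\cF$.
\end{enumerate}
\item Return $(\neg v_k,\cF)$.
\end{enumerate}
\noindent OUTPUT: A generic evaluation of $\Phi_k$ on $W$.

\noindent\hrulefill
\bigskip

Note that Step 3(b) discards the list $\cF$ accumulated so far. This is the source of the saving in Theorem \ref{thm:algorithm}.

\bigskip
\noindent\textbf{Example.} Consider the sentence $\exists x\,\forall y\,\exists z\ (f=0)$, where $f=(xy-1)z-y+1$.

Starting from the point $\C^0$, the recursive calls descend to $\texttt{GenEval}_4(\C^3)$, which returns \emph{false} with the exceptional variety $V(f)$. This surface dominates the $(x,y)$-plane and the atom is true on it. So $\texttt{GenEval}_3(\C^2)$ calls \texttt{Witness} and returns \emph{true} with the exceptional curve $H=\{xy=1\}$.

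Since $H$ dominates the $x$-line, $\texttt{GenEval}_2(\C)$ examines it next. On $H\times\C$ we have $f=1-y$, so $\texttt{GenEval}_3(H)$ returns \emph{false} with the exceptional point $(1,1)$. Now $\texttt{GenEval}_2(\C)$ calls \texttt{Witness} and returns \emph{false} with two exceptional points: $x=0$, which is missed by the projection of $H$, and $x=1$, which is the image of $(1,1)$.

Finally, $\texttt{GenEval}_1$ examines these points. At $x=0$ the value is \emph{true}, and so the sentence is true.

\begin{proposition}\label{prop:geneval}
Algorithm $\emph{\texttt{GenEval}}_k$ returns a generic evaluation $(v,\cE)$ of $\Phi_k$ on $W$. Let $B\ge2$ bound $\log s$, the size of $W$ and the dense size of each polynomial in $\varphi$. Then:
\begin{enumerate}[(i)]
\item every member of $\cE$ has size $B^{O(1)}$;
\item $\#\cE\le s^{\beta_{k+1}}B^{O(1)}$ if $k\le\omega$ and $v=v_k$, and $\#\cE\le s^{\beta_k}B^{O(1)}$ otherwise;
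\item the complexity is at most $s^{\beta_k+\beta_{k+1}-1}B^{O(1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use descending induction on $k$. For $k=\omega+1$, each atom has a constant value on $W\setminus\bigcup\cE$, and the algorithm performs $O(s)$ basic operations and one evaluation of $\varphi$. As $\beta_{\omega+1}=\beta_{\omega+2}=1$, all the assertions hold.

Let $k\le\omega$. The varieties added to $\cL$, counted with repetitions, form a tree with root $W\times\C^{n_k}$, in which the children of $Y$ are those added while processing $Y$. All of them dominate $W$, and the dimension drops from a parent to a child. So the tree has depth at most $n_k$, and the algorithm terminates.

We first prove correctness. Suppose the algorithm returns in Step 3(b). By Lemma \ref{lem:witness}, over each point of $W$ outside the returned varieties there is a point where $\Phi_{k+1}$ has the value $v_k$. So $\Phi_k$ has the value $v_k$ there.

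Suppose now that it returns in Step 4. Let $w\in W\setminus\bigcup\cF$ and $x\in\C^{n_k}$. Choose a node $Y$ of least dimension among those containing $(w,x)$, and let $(\neg v_k,\cE_Y)$ be its generic evaluation. Assume that $(w,x)\in E$ for some $E\in\cE_Y$. If $E$ dominates $W$, it is a node of smaller dimension; if it does not, then $w\in\bigcup\cF$. Both are impossible, so $\Phi_{k+1}(w,x)$ has the value $\neg v_k$. Since $x$ is arbitrary, so does $\Phi_k(w)$.

We turn to the estimates. Applying (i) for $k+1$ at most $n_k+1$ times along each branch, we see that all the nodes, and all the members of their lists, have size $B^{O(1)}$. The key point is the following consequence of (ii) for $k+1$, where $(v,\cE_Y)$ is the evaluation of a node $Y$:
\begin{equation}\label{eq:branching}
\#\cE_Y\le s^{\beta_{k+2}}B^{O(1)}\ \text{ if }v\ne v_k,\qquad\quad\#\cE_Y\le s^{\beta_{k+1}}B^{O(1)}\ \text{ if }v=v_k.
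\end{equation}
Indeed, for $k<\omega$ the condition $v\ne v_k$ means $v=v_{k+1}$, and for $k=\omega$ both exponents equal $1$.

Only nodes with $v\ne v_k$ have children. So the tree has at most $s^{n_k\beta_{k+2}}B^{O(1)}$ nodes, and Step 3(c) handles at most
$$s^{(n_k+1)\beta_{k+2}}B^{O(1)}=s^{\beta_k}B^{O(1)}$$
varieties in total. This proves (i) and (ii) when the algorithm returns in Step 4. When it returns in Step 3(b), they follow from Lemma \ref{lem:witness} and the second bound in (\ref{eq:branching}), since $\log(\#\cE_Y+1)=O(B)$.

Up to a factor $B^{O(1)}$, the recursive calls cost
$$s^{n_k\beta_{k+2}}\cdot s^{\beta_{k+1}+\beta_{k+2}-1}=s^{\beta_k+\beta_{k+1}-1}.$$
Up to the same factor, all the executions of Step 3(c) cost $s^{\beta_k}$, and the only call to \texttt{Witness} costs $s^{\beta_{k+1}}$. As $\beta_k,\beta_{k+1}\ge1$, this proves (iii).
\end{proof}

\subsection{Decision and quantifier elimination}

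The number of variables is fixed, so each input polynomial has dense size $(d\tau)^{O(1)}$. We may therefore apply Proposition \ref{prop:geneval} to $W=\C^{n_0}$ with $B=(d\tau\log s)^{O(1)}$.

If $n_0=0$, then $W$ is a point and has no nonempty proper subvarieties. Hence $\texttt{GenEval}_1(W)$ returns the truth value of the sentence, within $s^{\beta_1+\beta_2-1}B^{O(1)}$ bit operations.

If $n_0>0$, we apply $\texttt{GenEval}_1$ to $\C^{n_0}$, then to every variety in the list it returns, and so on. The dimension drops at each step, so these calls form a tree of depth at most $n_0$. By Proposition \ref{prop:geneval}, it has at most $s^{n_0\max\{\beta_1,\beta_2\}}B^{O(1)}$ nodes, each of size $B^{O(1)}$.

Let $(v_W,\cE_W)$ be the evaluation of a node $W$. Every point of $\C^{n_0}$ belongs to $W\setminus\bigcup\cE_W$ for a node $W$ of least dimension containing it. Therefore, the set defined by the input formula is
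$$\bigcup_{W:\ v_W=\text{true}}\Big(W\setminus\bigcup\cE_W\Big),$$
and the equations of these varieties give a quantifier-free description of it. Each node costs $s^{\beta_1+\beta_2-1}B^{O(1)}$ bit operations.

Since $\beta_1=\Po$ and $\beta_2=\Pe$, this proves Theorem \ref{thm:algorithm}. It also gives the upper bound in Theorem \ref{thm:exponents}(a), which completes the proof of that theorem.

\end{document}
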